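\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\title{The existence of subspace designs with blocks of arbitrary shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be any nonempty set of $r$-dimensional subspaces of $\mb F_q^s$. We prove that, for large $n$, the $r$-dimensional subspaces of $\mb F_q^n$ can be partitioned into linear copies of $H$ if and only if the degree divisibility conditions hold. The same is true for simple designs of every index. Keevash, Sah, and Sawhney proved the case in which $H$ is complete and the index is fixed. We also obtain versions for nearly complete hosts and for subspaces carrying colors, orders or any other finite structure.
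\end{abstract}
\maketitle

\section{Introduction}

For designs on finite sets, existence theorems are available whatever the shape of the blocks. Wilson \cite{Wil76} showed that a large complete graph decomposes into copies of a given graph whenever the edge counts and degrees allow it. After Keevash \cite{Kee14} proved the existence of Steiner systems, Glock, K\"uhn, Lo, and Osthus \cite{GKLO} extended Wilson's theorem to all uniform hypergraphs. Colored and ordered versions are due to Lamken and Wilson \cite{LW} for graphs and to Keevash \cite{Kee18} for hypergraphs.

For vector spaces, the general theory has concerned complete blocks, which consist of all $r$-dimensional subspaces (`$r$-spaces') of an $s$-space. Fazeli, Lovett, and Vardy \cite{FLV} obtained such designs with large index, and Braun, Etzion, \"Osterg\aa rd, Vardy, and Wassermann \cite{BEOVW} found the first nontrivial ones of index $1$ with $r>1$. Keevash, Sah, and Sawhney \cite{KSS} then proved that, for any fixed $q,s,r$ and index, the divisibility conditions suffice in large dimension. For $(s,r)=(3,2)$ and index $1$, the explicit threshold $10(q^2+q+1)$ was recently obtained in \cite{STS}.

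Other shapes have been proposed as well. Buratti, Naki\'c, and Wassermann \cite{BNW} introduced graph decompositions over finite fields. More general linear decomposition problems are raised in \cite[Section~3.5]{KSS}, and \cite[Section~2.8]{KSS} conjectures informally that the extensions in \cite{Kee18} have $q$-analogues under suitable lattice conditions. In this paper we solve the existence problem for every shape.

Write $\Gr(V,r)$ for the set of $r$-spaces in $V$, and $\qb nr=|\Gr(\mb F_q^n,r)|$. Throughout, $r\ge1$.

\begin{definition}
A \emph{pattern} is a nonempty set $H\subseteq\Gr(\mb F_q^s,r)$. A \emph{copy} of $H$ is its image under an injective linear map defined on its span. An \emph{$H$-design of index $\lambda$} on $V=\mb F_q^n$ is a multiset of copies of $H$ in $V$ such that each $r$-space belongs to exactly $\lambda$ of them. It is \emph{simple} if no copy is repeated. The \emph{degree} of a subspace in $H$ is the number of members of $H$ containing it, and $g_i(H)$ is the greatest common divisor of the degrees of the $i$-spaces. Finally, $D_H(n)$ is the number of copies of $H$ in $V$ to which a given $r$-space belongs.
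\end{definition}

A simple $H$-design has index at most $D_H(n)$, so the following covers every possible index.

\begin{theorem}\label{thm:main}
Fix $q,s$ and let $n\ge n_0(q,s)$. For every pattern $H\subseteq\Gr(\mb F_q^s,r)$ and every $1\le\lambda\le D_H(n)$, there is a simple $H$-design of index $\lambda$ on $\mb F_q^n$ if and only if
\begin{equation}\label{eq:div}
g_i(H)\ \Big|\ \lambda\qb{n-i}{r-i}\qquad\text{for all }0\le i<r.
\end{equation}
\end{theorem}

For $H=\Gr(\mb F_q^s,r)$ we have $g_i(H)=\qb{s-i}{r-i}$, so this contains \cite[Theorems~1.2 and~1.4]{KSS}. For $r=1$ and $\lambda=1$ it says that any set of points tiles a large projective space as soon as its size divides the number of points. It also identifies the patterns that tile some Grassmannian.

\begin{corollary}\label{cor:tile}
If $|H|$ is coprime to $q$ then $H$-designs of index $1$ exist for all large $n$ in some arithmetic progression. Otherwise they exist for no $n\ge r$.
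\end{corollary}

We deduce Theorem~\ref{thm:main} from an algebraic result (Theorem~\ref{thm:lattice}) and the following decomposition theorem. We identify sets with their indicator vectors. As in \cite{KSS}, a set of $r$-spaces of $\mb F_q^n$ is \emph{$\theta$-bounded} if every $(r-1)$-space lies in at most $\theta q^n$ of its members.

\begin{theorem}\label{thm:host}
Let $\mc H$ be a finite family of patterns of $r$-spaces, and let $H\in\mc H$ have $|H|\ge2$. There is $\eps>0$ such that the following holds for large $n$ and all $1\le\lambda\le D_H(n)/2$. Suppose that $G\colon\Gr(\mb F_q^n,r)\to\{0,\ldots,\lambda\}$ equals $\lambda$ outside an $\eps$-bounded set. If $G$ is an integer combination of copies of members of $\mc H$, then it is a sum of distinct such copies.
\end{theorem}

\begin{remark}
Here degree conditions cannot replace the integrality hypothesis. For instance, if a set of points over $\mb F_2$ is a disjoint union of lines, then its vectors sum to zero. A main point of Theorem~\ref{thm:main} is that, for the complete host, such obstructions add nothing to \eqref{eq:div}. For complete $H$ this was shown by Ray-Chaudhuri and Singhi \cite{RCS}.
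\end{remark}

Our last result allows the $r$-spaces to carry extra structure.

\begin{definition}\label{def:dec}
Let $\Omega$ be a nonempty finite set on which $\GL_r(\mb F_q)$ acts. The set $\Omega_e$ of \emph{decorations} of an $r$-space $e$ consists of the pairs $(\beta,\omega)$, where $\beta\colon\mb F_q^r\to e$ is an isomorphism and $\omega\in\Omega$, modulo $(\beta g,\omega)\sim(\beta,g\omega)$. Let $\Omega(V)$ be the disjoint union of the $\Omega_e$ over $e\in\Gr(V,r)$. A \emph{decorated pattern} is a nonempty subset of some $\Omega(\mb F_q^s)$. Injective linear maps transport decorations, so copies are defined as before.

Given a family of decorated patterns, a \emph{$c$-fold decomposition} of $\Omega(V)$ is a multiset of copies covering each element exactly $c$ times. It is \emph{locally resolvable} if, for each $e$, the nonempty intersections of its members with $\Omega_e$ can be grouped into $c$ partitions of $\Omega_e$.
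\end{definition}

Colors, ordered bases and flags are all decorations. If $r=2$ and $\Omega$ is the set of pairs of points on a projective line, then $\Omega(V)$ is the complete graph on the points of $V$, which is the setting of \cite{BNW}.

\begin{theorem}\label{thm:dec}
Fix $q,r,\Omega$ and a finite family of decorated patterns, and let $V=\mb F_q^n$ with $n$ large. Then $\Omega(V)$ can be partitioned into copies if and only if the integers $c\ge1$ for which it has a locally resolvable $c$-fold decomposition have greatest common divisor $1$.
\end{theorem}

\begin{remark}
Suppose that no pattern has two elements on the same $r$-space. Then local resolvability is automatic. The condition now says that $\Omega(V)$ has a fractional decomposition and is an integer combination of the copies used by it: to obtain consecutive values of $c$, add the integer solution to a large multiple of the fractional one. If also $\Omega$ is a single orbit, uniform weights give a fractional decomposition, and only the lattice condition remains. This proves a form of the conjecture in \cite{KSS}, for complete hosts and a fixed set of decorations.
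\end{remark}

\subsection{New techniques}
The main difficulty in Theorem~\ref{thm:main} lies at the characteristic $p$ of $\mb F_q$, where the lattice generated by the copies of $H$ is not described by degrees. We show that it contains the required constant vector without determining it. The vector space Ramsey theorem supplies one relation among complete Grassmannians, and a descending induction turns this relation into the vanishing of each large Grassmannian in the quotient.

The absorber needs a sparse generating set for part of this lattice. We take from \cite{KSS} the use of subgroup chains and of several independent sparse colors. We combine these with a majority argument in the spirit of Blum, Luby, and Rubinfeld \cite{BLR}, which makes no use of the shape of $H$.

\section{Proof strategy}

\subsection{Absorption}
For Theorem~\ref{thm:host} we use the outline of Delcourt and Postle \cite{DP} and Keevash \cite{Kee24}. We reserve a sparse random set $R$ of $r$-spaces, and build a sparse set $A$ such that $A\cup J$ decomposes for every $J\subseteq R$ in the lattice. We cover almost all of the rest by rounding a fractional decomposition. The leftover is covered with the help of $R$, and $A$ absorbs the unused part of $R$.

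\subsection{Decorated patterns}
For Theorem~\ref{thm:dec} we consider all sets of $r$-spaces on which the decorated problem can be solved, and use these sets as undecorated patterns. Our divisibility conditions involve only greatest common divisors, so finitely many such sets suffice. This is modeled on Wilson's closure theory \cite{Wil72}, and it depends on having a theorem for arbitrary shapes.

\subsection{Possible future directions}
The use of Ramsey's theorem makes our $n_0$ enormous, and we give no effective threshold in Theorem~\ref{thm:dec}. It would be interesting to have reasonable bounds, and to find the best $\eps$ in Theorem~\ref{thm:host}. We do not treat problems in which the number of colors grows with $n$.

\subsection{Organization}
Section~\ref{sec:prelim} contains the probabilistic tools and Section~\ref{sec:exch} the finite gadgets. Section~\ref{sec:int} solves the integral problem. The absorber is built in Section~\ref{sec:abs} and the approximate decomposition in Section~\ref{sec:approx}. Section~\ref{sec:final} completes the proofs.

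\section{Preliminaries and setup}\label{sec:prelim}

\subsection{Setup and notation}
Let $V=\mb F_q^n$ and $N=q^n$, with $n$ large. Fix $\mc H$ and $H$ as in Theorem~\ref{thm:host}. We may assume that $H$ spans $\mb F_q^s$, so $s>r$. Put $k=|H|$ and $D=D_H(n)=\Theta(N^{s-r})$. Let $\mc L\subseteq\mb Z^{\Gr(V,r)}$ be generated by the copies of members of $\mc H$. We identify a subspace with the corresponding basis vector. Implicit constants do not depend on $n$ or $\lambda$, and `whp' means with probability tending to $1$. Every nonzero Gaussian binomial coefficient is $1$ modulo $p$.

A list of subspaces of dimension at least $r$ is \emph{$\theta$-bounded} if each $(r-1)$-space lies in at most $\theta N$ entries. A list of copies is $\theta$-bounded if the list of their spans is. In the rest of this section, all subspaces of $V$ have dimension $O(1)$.

\begin{lemma}\label{lem:count}
\begin{enumerate}
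\item[(a)] Given $F,X$, there are $O(N^{v-d})$ $v$-spaces $Y$ with $X\leqslant F+Y$, where $d=\dim X-\dim(X\cap F)$.
\item[(b)] For $j<r$, a $j$-space lies in $O(\theta N^{r-j})$ entries of a $\theta$-bounded list.
\item[(c)] If $B$ is a $\theta$-bounded set of $r$-spaces, there are $O(\theta N^v)$ $v$-spaces $Y$ such that $F+Y$ contains a member of $B$ not contained in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $Y$ must contain a $d$-subspace of $F+X$. For (b), sum over the $(r-1)$-spaces containing the $j$-space. For (c), group the members of $B$ by their intersection with $F$ and multiply the first two bounds.
\end{proof}

\subsection{Concentration and disjoint extensions}

\begin{lemma}\label{lem:conc}
Give the subspaces of $V$ independent random labels. Fix $F$ and $v\ge1$. Attach to each $W\geqslant F$ of dimension $\dim F+v$ a set of $O(1)$ events, determined by the labels of the subspaces of $W$ not contained in $F$. With probability $1-\exp(-\Omega(N^{1/3}))$, the number of events that occur is within $N^{v-1/3}$ of its mean.
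\end{lemma}
\begin{proof}
For $1\le j\le v$ there are $O(N^j)$ subspaces whose image in $V/F$ has dimension $j$, and each affects $O(N^{v-j})$ events. Apply the Azuma--Hoeffding inequality; the squares of the effects sum to $O(N^{2v-1})$.
\end{proof}

\begin{lemma}\label{lem:greedy}
Let $\mc F_1,\ldots,\mc F_m$ be families of $O(1)$ subspaces each, which together form a $\theta$-bounded list. Let $\mc Y_1,\ldots,\mc Y_m\subseteq\Gr(V,v)$ have size at least $\omega N^v$. Suppose that $N^{-1/2}\le\theta\le c\omega^2$ and that $B\subseteq\Gr(V,r)$ is $c\omega$-bounded, where $c>0$ is a small constant. Then there are $Y_i\in\mc Y_i$ with the following properties.
\begin{itemize}
\item The list of all $F+Y_i$, for $i\le m$ and $F\in\mc F_i$, is $O(\theta/\omega)$-bounded.
\item Call an $r$-space \emph{new at step $i$} if it lies in $F+Y_i$ but not in $F$, for some $F\in\mc F_i$. Then no new $r$-space belongs to $B$, and none is new at two steps.
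\end{itemize}
\end{lemma}
\begin{proof}
Choose the $Y_i$ in order, stopping if the list built so far is not $(C\theta/\omega)$-bounded, where $C$ is a large constant. Call $Y\in\mc Y_i$ valid if none of its new $r$-spaces belongs to $B$ or lies in an earlier entry. By Lemma~\ref{lem:count}(c), $O((c\omega+C\theta/\omega)N^v)$ choices are invalid. This is at most $\omega N^v/2$ if $c$ is small in terms of $C$. Take a uniformly random valid choice.

Fix an $(r-1)$-space $X$. If $F\in\mc F_i$ and $\dim(X\cap F)=j$, then $X\leqslant F+Y_i$ has conditional probability $O(\omega^{-1}N^{-(r-1-j)})$. By Lemma~\ref{lem:count}(b), these bounds sum to $O(\theta N/\omega)$, with a constant independent of $C$. Each step adds $O(1)$ entries. By the Chernoff bound for adapted sequences, $X$ lies in more than $C\theta N/\omega$ entries with probability $\exp(-\Omega(N^{1/2}))$. A union bound over $X$ finishes the proof.
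\end{proof}

\section{Subspace exchanges}\label{sec:exch}

In this section an \emph{edge} is an $r$-space, possibly decorated, and every pattern has at most one edge on each $r$-space. Decorations will be needed only for Theorem~\ref{thm:dec}. Given spaces $U,Y$ and $f\in\Hom(U,Y)$, the \emph{lift} $Q^f$ of an object $Q$ in $U$ is its image in $U\oplus Y$ under $u\mapsto u+f(u)$. A lift $e^f$ of an edge determines $e$ and $f|_e$, and it lies in $U$ exactly when $f|_e=0$.

The next lemma is a $q$-analogue of the block spreading method of Wilson and Blanchard (see \cite{Bla}).

\begin{lemma}\label{lem:lift}
Let $U$ be finite-dimensional and let $\mb K$ be a finite extension of $\mb F_q$ with $|\mb K|>|\Gr(U,r)|^2$. There are a finite-dimensional space $Y$ and additive maps $\tau_e\colon\Hom(e,Y)\to\mb K$, one for each $r$-space $e\leqslant U$, such that the sets $E(e,a)=\{e^f:\tau_e(f)=a\}$ have the following properties.
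\begin{enumerate}
\item[(a)] For each pattern $Q$ in $U$ and any labels $(a_e)\in\mb K^Q$, the set $\bigcup_{e\in Q}E(e,a_e)$ has a partition into lifts of $Q$.
\item[(b)] If all labels are $0$, there is such a partition containing $Q$, and there is one in which no part contains two edges of $Q$.
\item[(c)] For $i<r$, each lift of an $i$-subspace of $e$ lies in exactly $p^{b_i}$ members of $E(e,a)$, where $b_i\ge1$ depends only on $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y=\mb K^I$, where $I=\{*\}\cup(\Gr(U,r)\times\{1,\ldots,r\})$. Fix a basis $u_{e,1},\ldots,u_{e,r}$ of each $e$, and let $\tau_e(f)$ be the sum over $j$ of the $(e,j)$-coordinate of $f(u_{e,j})$. This is $\mb K$-linear in $f$. A proper subspace of $e$ omits some $u_{e,j}$, so $\tau_e$ is nonzero on the maps vanishing on that subspace. This gives (c), with $p^{b_i}=|\mb K|^{(r-i)|I|-1}$.

Fix $e\in Q$ and $f\in\Hom(U,Y)$. For each other $e'\in Q$, some $u_{e',j}$ lies outside $e$, and only $\tau_{e'}$ reads the coordinate $(e',j)$. So we can change all the values $\tau_{e'}(f)$ at will while keeping $f|_e$ fixed. Hence every label vector is attained, and
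\[Z=\{f\in\Hom(U,Y):\tau_e(f)=0\text{ for all }e\in Q\}\]
restricts onto each $\ker\tau_e$. The kernels $Z_e$ of these restrictions have equal dimension. A $\mb K$-space is not a union of fewer than $|\mb K|$ proper subspaces, so we can build a common complement $C$ to the $Z_e$ in $Z$, one vector at a time. Then $C$ restricts bijectively to each $\ker\tau_e$. If $\tau_e(f)=a_e$ for all $e\in Q$, the lifts by $f+C$ prove (a).

For (b), the choice $f=0$ gives the first partition. The coordinate $*$ shows that $Z_e\ne Z_{e'}$ for $e\ne e'$, so $C+(Z_e\cap Z_{e'})$ is a proper subspace of $Z$. Choose $f\in Z$ outside all of these. Then no member of $f+C$ vanishes on two edges of $Q$.
\end{proof}

We now assemble a finite absorber. The assembly is that of Delcourt, Kelly, and Postle \cite{DKP}, with their boosters and hinges supplied by Lemma~\ref{lem:lift}.

\begin{proposition}\label{prop:finite}
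Let $J$ be a set of edges in a finite-dimensional space $U$, and suppose that $J=\sum_{Q\in\Phi^+}Q-\sum_{Q\in\Phi^-}Q$ for lists $\Phi^\pm$ of patterns in $U$. There are a finite-dimensional space $Y$ and a set $A$ of edges in $U\oplus Y$, none lying in $U$ and no two on the same $r$-space, such that both $A$ and $A\cup J$ have partitions into lifts of entries of $\Phi^\pm$.
\end{proposition}
\begin{proof}
For each entry $Q$ of $\Phi^\pm$, apply Lemma~\ref{lem:lift} to $U$ with a new direct summand, and put $A_Q=\bigcup_{e\in Q}E(e,0)\setminus Q$. By (b), we may partition $A_Q$ into lifts; call this the \emph{off} state. We may also partition it into lifts and sets $Q[e]\setminus\{e\}$ for $e\in Q$, where $Q[e]$ is a lift containing $e$; call this the \emph{on} state. Let $U_1$ be the ambient space so far.

For each edge $e$, match the negative entries containing $e$ to distinct positive entries containing $e$. One positive entry is left if $e\in J$, and none otherwise. For a matched pair $Q^+,Q^-$, put $P^\pm=Q^\pm[e]$. These patterns have only the $r$-space of $e$ in common. Apply Lemma~\ref{lem:lift} to $U_1$ with a new summand, and let
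\[T=E(e,1)\cup\bigcup_{e'\in P^+\cup P^-}E(e',0).\]
Lift $P^+$ with all labels $0$, and lift $P^-$ with label $1$ at $e$ and $0$ elsewhere. This gives a partition of $T$ containing $P^+$. By symmetry there is one containing $P^-$. So the \emph{hinge} $T\setminus(P^+\cup P^-)$ can be partitioned together with either $P^+\setminus\{e\}$ or $P^-\setminus\{e\}$. It has no edge in $U_1$.

Let $A$ be the disjoint union of the sets $A_Q$ and the hinges. To partition $A$, turn the positive entries off and the negative ones on, and combine each $Q^-[e]\setminus\{e\}$ with its hinge. To partition $A\cup J$, reverse the states, and combine each $Q^+[e]\setminus\{e\}$ with its hinge or, if it is unmatched, with $e\in J$. A lift of a lift is a lift, so all parts have the required form.
\end{proof}

\section{Integral decomposition}\label{sec:int}

Let $g_i=g_i(\mc H)$ be the greatest common divisor of the $g_i(H')$ over $H'\in\mc H$.

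\begin{theorem}\label{thm:lattice}
For large $n$ and any integer $\lambda$, we have $\lambda\Gr(V,r)\in\mc L$ if and only if $g_i\mid\lambda\qb{n-i}{r-i}$ for all $0\le i<r$.
\end{theorem}

\subsection{Away from the characteristic}
Let $\Lambda=\mb Z[1/p]$. Over $\Lambda$ we can correct degrees one dimension at a time, as is done for sets in \cite{GJ,Wil99}. For complete blocks in vector spaces, compare \cite{Jam,RCS}.

Let $\partial_i$ be the linear map sending a subspace to the sum of its $i$-subspaces. A combination $J$ of $t$-spaces is \emph{null} if $t=0$ or $\partial_{t-1}J=0$.

Take independent vectors $v_1,v_1',\ldots,v_t,v_t'$, and let $W_j$ be the span of the first $2j$. Let $\nu_j$ be the indicator of $v_j+W_{j-1}$ minus the indicator of $v_j'+W_{j-1}$. Given a space $T$ with basis $u_1,\ldots,u_t$, give each linear map $\phi\colon T\to W_t$ the weight $\nu(\phi)=\prod_j\nu_j(\phi(u_j))$. Maps of nonzero weight are injective. We call $\mathsf O=\sum_\phi\nu(\phi)\phi(T)$ a \emph{$t$-octahedron} with \emph{carrier} $W_t$.

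For every proper subspace $T'<T$,
\begin{equation}\label{eq:null}
\text{the total weight of the maps with any given restriction to $T'$ is zero.}
\end{equation}
To see this, assume that $T'$ is a hyperplane, and let $l$ be least with $u_l\notin T'$. Then $T'$ has a basis consisting of the $u_j$ for $j<l$ and of vectors $u_j-c_ju_l$ for $j>l$. For $j>l$, the function $\nu_j$ is invariant under translation by $W_l$. So the total weight has the factor $\sum_v\nu_l(v)=0$. In particular, octahedra are null.

\begin{lemma}\label{lem:oct}
For any finite-dimensional $U$, every null $J\in\Lambda^{\Gr(U,t)}$ is a $\Lambda$-combination of $t$-octahedra in $U$.
\end{lemma}
\begin{proof}
We may work over $\Lambda[\zeta]$, where $\zeta$ is a primitive $p$th root of unity, since this ring has a $\Lambda$-basis containing $1$. We induct on $t$ and then on $\dim U$. The case $t=0$ is trivial. Inclusion matrices of subspaces have full rank over $\mb Q$ \cite{Kan}, so $J=0$ if $\dim U<2t$. Otherwise fix a hyperplane $Y$, a vector $u\notin Y$, and a nontrivial additive character $\psi$ of $\mb F_q$. By Fourier inversion, the vectors
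\[b(X,\chi)=\sum_{y\in Y}\psi(\chi(y))\,(X+\langle u+y\rangle),\qquad\chi\in Y^*,\quad X\in\Gr(\ker\chi,t-1),\]
form a basis for the combinations of $t$-spaces not contained in $Y$. Write this part of $J$ as $\sum Z_\chi(X)b(X,\chi)$. If $t\ge2$, the part of $\partial_{t-1}b(X,\chi)$ outside $Y$ is $q\sum_{X'}b(X',\chi)$, summed over the hyperplanes $X'$ of $X$. Hence each $Z_\chi$ is null, and so is a combination of $(t-1)$-octahedra in $\ker\chi$.

Let $\mathsf O$ be one of these, with carrier $W$. For $v\notin W$ put $\mathsf O*v=\sum_X\sum_{w\in W}\mathsf O(X)(X+\langle v+w\rangle)$. Then $\mathsf O*v-\mathsf O*v'$ is a $t$-octahedron whenever $v,v'$ are independent modulo $W$, and
\[\sum_X\mathsf O(X)b(X,\chi)=|W|^{-1}\sum_{y\in Y}\psi(\chi(y))\,\mathsf O*(u+y).\]
If $\chi\ne0$, choose $z$ with $\chi(z)=1$. The coefficients sum to zero along each coset of $\langle z\rangle$, so the right side is a combination of octahedra. If $\chi=0$, choose $v'\in Y\setminus W$, which is possible as $\dim Y\ge2t-1$. Then $\mathsf O*(u+y)$ agrees outside $Y$ with the octahedron $\mathsf O*(u+y)-\mathsf O*v'$. Subtracting octahedra therefore leaves a null vector inside $Y$, and induction applies.
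\end{proof}

\begin{proposition}\label{prop:away}
Suppose that all members of $\mc H$ lie in $\mb F_q^m$ and $n\ge m+r$. If $J\in\Lambda^{\Gr(V,r)}$ and all entries of $\partial_iJ$ lie in $g_i\Lambda$ for each $i<r$, then $J\in\Lambda\mc L$.
\end{proposition}
\begin{proof}
We first claim that $g_i\mathsf O\in\partial_i(\Lambda\mc L)$ for every $i$-octahedron $\mathsf O$, where $0\le i\le r$ and $g_r=1$. Let $W$ be its carrier. Let $T\leqslant\mb F_q^m$ be an $i$-space of degree $a$ in $H'\in\mc H$. Choose a complement $E$ to $T$, and an injective linear $\iota\colon E\to V$ whose image meets $W$ trivially. Consider all linear maps $\phi\colon\mb F_q^m\to V$ with $\phi(T)\leqslant W$ and $\phi|_E-\iota\in\Hom(E,W)$, weighted by $\nu(\phi|_T)$. Those of nonzero weight are injective.

The weighted sum of $\phi(T)$ is $|W|^{m-i}\mathsf O$. For another $i$-space $T'$, extend a basis of $T'\cap T$ to one of $T'$. The added vectors have independent $E$-components. Summing over $\phi|_E$ thus makes their images uniform on a product of cosets of $W$, whatever $\phi|_T$ is. By \eqref{eq:null}, the weighted sum of $\phi(T')$ is zero. So the weighted sum of $\partial_i\phi(H')$ is $a|W|^{m-i}\mathsf O$, and the claim follows.

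Now take $i=0,\ldots,r$ in turn, assuming that $\partial_{i-1}J=0$ if $i>0$. Then $g_i^{-1}\partial_iJ$ is null. By Lemma~\ref{lem:oct} and the claim, subtracting an element of $\Lambda\mc L$ makes $\partial_iJ=0$. This preserves the hypothesis on $J$. After the last step $J=0$.
\end{proof}

Apply this to the family $\{H\}$, with $n=r+s$ and $J$ a suitable multiple of one $r$-space. Clearing denominators gives an integer $\Delta=\Delta(H)\ge2$ such that
\begin{equation}\label{eq:decode}
\text{$\Delta e$ is an integer combination of copies of $H$ inside any $(r+s)$-space containing $e$.}
\end{equation}

\subsection{At the characteristic}
Here we work with finitely supported vectors on the subspaces of an $\mb F_q$-space $\mb V$ of countably infinite dimension. \emph{Invariant} means invariant under $\GL(\mb V)$. For finite-dimensional $Y\leqslant U$, let $S_t(U,Y)$ be the sum of the $t$-spaces $X\leqslant U$ with $X+Y=U$. Note that $S_t(U,U)=\Gr(U,t)$.

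\begin{lemma}\label{lem:cube}
A nonzero invariant subspace $I$ of $\mb F_p[\Gr(\mb V,t)]$ contains $S_t(U,Y)$ whenever $\dim U/Y=t$ and $\dim Y$ is large enough.
\end{lemma}
\begin{proof}
Take a nonzero $\rho\in I$, with support $T_0,\ldots,T_d$ spanning $E$. For $1\le j\le d$, choose a projection $\pi_j\colon E\to T_0$ that kills a nonzero vector of $T_j$. Let $y_1,\ldots,y_d$ be independent modulo $E$, with span $Y_0$. Sum the images of $\rho$ under the injective maps
\[v\mapsto v+\sum_j\alpha_j(\pi_jv)y_j,\qquad\alpha_1,\ldots,\alpha_d\in T_0^*.\]
For $j\ge1$, the image of $T_j$ does not change when we add to $\alpha_j$ a functional vanishing on $\pi_j(T_j)\ne T_0$. So $T_j$ contributes zero modulo $p$. The images of $T_0$ run once through the complements of $Y_0$ in $T_0+Y_0$. This proves the result for $\dim Y=d$. For larger $Y$, fix a $d$-space $Y_0\leqslant Y$ and group the complements $X$ of $Y$ according to $X+Y_0$.
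\end{proof}

The next lemma is the key step.

\begin{lemma}\label{lem:descent}
Let $I$ be an invariant subspace of $\mb F_p[\Gr(\mb V,t)]$. Suppose that for every $m\ge t$ it contains a vector $\sum_W\rho(W)\Gr(W,t)$, summed over $m$-spaces $W$, with $\sum_W\rho(W)\ne0$. Then $\Gr(U,t)\in I$ whenever $\dim U$ is large enough.
\end{lemma}
\begin{proof}
Write $S(U,Y)$ for the class of $S_t(U,Y)$ modulo $I$. We show by descending induction on $j\le t$ that there is $d_j\ge1$ with
\[S(U,Y)=0\quad\text{whenever }\dim U/Y\ge j\text{ and }\dim Y\ge d_j.\]
The case $j=0$ proves the lemma. The hypothesis for $m=t$ gives $I\ne0$, so the case $j=t$ follows from Lemma~\ref{lem:cube}.

Assume the case $j+1$. Let $Y\leqslant Y'\leqslant U'$, with $\dim U'/Y'=j$ and $\dim Y\ge d_{j+1}$. Group the terms $X$ of $S_t(U',Y')$ according to $U=X+Y$. Groups with $\dim U/Y>j$ vanish, so
\begin{equation}\label{eq:add}
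S(U',Y')=\sum_{U:\ U+Y'=U',\ U\cap Y'=Y}S(U,Y).
\end{equation}

Take $\rho$ from the hypothesis, with $m\ge d_{j+1}+t$, and let $E$ be the span of its support. For a $j$-space $Z$ put $\deg Z=\sum_{W\geqslant Z}\rho(W)$. These numbers sum to $\qb mj\sum_W\rho(W)\ne0$. Choose $Z_0$ with $\deg Z_0\ne0$, a complement $E_0$ to $Z_0$ in $E$, and a $d_{j+1}$-space $Y$ with $Y\cap E=0$.

For $f\in\Hom(E/E_0,Y)$ let $\phi_f(v)=v+f(v+E_0)$. Apply all these maps to the given vector of $I$ and add the results. A $t$-space that does not map onto $E/E_0$ contributes zero modulo $p$. So only those $W$ with $W+E_0=E$ contribute. For such $W$ put $W_0=W\cap E_0$. The contribution of $\Gr(W,t)$ is
\[\sum_fS(\phi_f(W),W_0)=S(W+Y,W_0+Y)=\sum_{Z:\ Z\oplus W_0=W}S(Z+Y,Y).\]
Both equalities are instances of \eqref{eq:add}, whose smallest space is $W_0$ in the first and $Y$ in the second. Summing over $W$ gives
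\begin{equation}\label{eq:rel}
\sum_{Z:\ Z\oplus E_0=E}(\deg Z)\,S(Z+Y,Y)=0.
\end{equation}

Let $\mb V'\geqslant E$ be a complement to $Y$ in $\mb V$. The linear map $Z\mapsto S(Z+Y,Y)$ on $\mb F_p[\Gr(\mb V',j)]$ has a $\GL(\mb V')$-invariant kernel, which is nonzero by \eqref{eq:rel}. By Lemma~\ref{lem:cube}, this kernel contains $S_j(U_1,Y_1)$ whenever $Y_1\leqslant U_1\leqslant\mb V'$, $\dim U_1/Y_1=j$ and $\dim Y_1$ is large. By \eqref{eq:add}, the image of $S_j(U_1,Y_1)$ is $S(U_1+Y,Y_1+Y)$. So this class vanishes, and invariance gives the case $j$.
\end{proof}

We use the theorem of Graham, Leeb, and Rothschild \cite{GLR}: for every finite coloring of $\Gr(\mb V,r)$ and every $m$, some $m$-space has all its $r$-subspaces of one color. Let $\mb Z_{(p)}$ be the ring of rationals with denominator prime to $p$.

\begin{proposition}\label{prop:at}
For every pattern $H$ and all large $n$, the vector $|H|\Gr(V,r)$ is a $\mb Z_{(p)}$-combination of copies of $H$ in $V$.
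\end{proposition}
\begin{proof}
We may assume that $|H|\ge2$. Let $M$ be the quotient of $\mb Z_{(p)}[\Gr(\mb V,r)]$ by the span of the copies of $H$. By \eqref{eq:decode}, $p^aM=0$ for some $a$. For an $m$-space $W$ with $m\ge r$, let $\kappa(W)\in M$ be the class of $|H|\Gr(W,r)/\qb mr$. Let $M_m$ be the span of these classes. If $\dim U\ge m$, then $\kappa(U)$ is the average of $\kappa(W)$ over the $m$-subspaces of $U$.

We claim that for each $m\ge r$ there is a relation $\sum_W\rho(W)\kappa(W)=0$ among $m$-spaces with $\sum_W\rho(W)\notin p\mb Z_{(p)}$. If not, $\kappa(W)\mapsto1/p$ defines a homomorphism $M_m\to\mb Q/\mb Z$. As $\mb Q/\mb Z$ is divisible, it extends to a homomorphism $f$ on $M$, which takes at most $p^a$ values. By the Ramsey theorem, $f$ has a constant value $c$ on the $r$-subspaces of some $(m+s)$-space. This space contains a copy of $H$, so $|H|c=0$. It also contains an $m$-space $W$, and $f(\kappa(W))=|H|c$. This contradiction proves the claim.

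Fix $t\ge r$, and let $I$ be the kernel of the map $\mb F_p[\Gr(\mb V,t)]\to M_t/pM_t$ given by $W\mapsto\kappa(W)$. This map sends $\Gr(U,t)$ to the class of $\kappa(U)$ when $\dim U\ge t$. The claim is therefore the hypothesis of Lemma~\ref{lem:descent}, and we obtain $M_m\subseteq pM_t$ for large $m$. After $a$ repetitions, $M_m=0$ for some $m$.

Thus $|H|\Gr(W,r)$ is a $\mb Z_{(p)}$-combination of copies when $\dim W=m$. The combination involves finitely many dimensions, so for large $n$ it can be placed in $V$ for every $m$-space $W\leqslant V$. Averaging over $W$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
For necessity, apply $\partial_i$. Conversely, Proposition~\ref{prop:away} shows that the order of $\lambda\Gr(V,r)$ modulo $\mc L$ is a power of $p$. Some $H'\in\mc H$ has $|H'|$ of the same $p$-adic valuation as $g_0$, and this is at most the valuation of $\lambda$. So by Proposition~\ref{prop:at} the order is also prime to $p$.
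\end{proof}

\section{The absorber}\label{sec:abs}

\subsection{A sparse generating set}

\begin{proposition}\label{prop:gen}
Fix $0<\rho\le1/2$ and put $\xi=\rho/(12k)$. For every $N^{-\rho}$-bounded $R\subseteq\Gr(V,r)$ there is an $N^{-\xi}$-bounded list $\mc Q$ of copies of members of $\mc H$, covering $R$, such that every $J\in\mc L$ supported on $R$ is congruent modulo $\Delta$ to an integer combination of $\mc Q$.
\end{proposition}
\begin{proof}
Let $\pi=N^{-3\xi}$, let $u$ be a large constant, and let $h$ be the largest size of a member of $\mc H$. Form independent sets $R_1,\ldots,R_u$, each including every $r$-space independently with probability $\pi$. A \emph{$j$-petal at $e$} is a copy $P$ of $H$ with $e\in P$ and $P\setminus\{e\}\subseteq R_j$. Since $\pi^{2k}\ge N^{-1/4}$, Lemma~\ref{lem:conc} gives the following with probability $1-\exp(-\Omega(N^{1/3}))$.
\begin{enumerate}
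\item[(i)] Each $e$ has $(1+o(1))\pi^{k-1}D$ $j$-petals. For $j\ne l$, there are $(1+o(1))\pi^{2k-2}D$ copies that are both $j$-petals and $l$-petals at $e$.
\item[(ii)] For each $(r-1)$-space $X$, there are $O(\pi^{k-1}N^{s-r+1})$ pairs $(e,P)$ such that $P$ is a $j$-petal at $e$ whose span contains $X$.
\end{enumerate}

\emph{Sampling.} A \emph{$j$-flower} on a copy $Q$ of a member of $\mc H$ is a choice of a $j$-petal $P_e$ at every $e\in Q$. Its \emph{value} $Q-\sum_eP_e$ is supported on $R_j$. For each $j$ and each member of $\mc H$, sample $m=\lceil\pi^{1/2}N^r\rceil$ independent $j$-flowers, choosing $Q$ uniformly and then the petals uniformly and independently. Let $\Gamma_j\leqslant(\mb Z/\Delta\mb Z)^{R_j}$ be generated by their values. Let $\beta_j(Q)$ be the proportion of $j$-flowers on $Q$ whose value is outside $\Gamma_j$. If some $e$ has no $j$-petal, we instead sample nothing and put $\beta_j(Q)=1$.

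In a sequence of independent samples, the probability that the next one enlarges the generated group does not increase with time. There are at most $|R_j|\log_2\Delta$ enlargements. So a further sample lies outside $\Gamma_j$ with probability at most $|R_j|\log_2\Delta/m$, given $R_j$. The experiment is invariant under $\GL(V)$, which is transitive on the copies of each pattern. Hence $\mb E\beta_j(Q)=O(\pi^{1/2})$ for \emph{every} $Q$. Markov's inequality, independence over $j$, and a union bound over the $N^{O(1)}$ copies show that whp, if $u$ is large,
\begin{enumerate}
\item[(iii)] for every $Q$ there is $j$ with $\beta_j(Q)<1/(4h)$.
\end{enumerate}

Fix an $(r-1)$-space $X$. In one sample, the span of $Q$ contains $X$ with probability $O(N^{1-r})$. By (i), a given pair $(e,P)$ occurs with probability $O(N^{-s}\pi^{1-k})$. So by (ii), the span of some petal contains $X$ with probability $O(N^{1-r})$. By the Chernoff bound, the list $\mc Q_0$ of all sampled copies and petals is whp $O(\pi^{1/2})$-bounded.

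\emph{Majorities.} Call a $j$-petal at $e$ \emph{$j$-popular} if at least three quarters of the $j$-petals at $e$ are congruent to it modulo $\Gamma_j$. The $j$-popular petals at $e$, if there are any, form one congruence class. This class is independent of $R_l$ for $l\ne j$. By (i) and Lemma~\ref{lem:conc}, whp every such class contains at least $(3/4-o(1))\pi^{2k-2}D$ $l$-petals at $e$. So if $e$ has both $j$-popular and $l$-popular petals, then (i) shows that some petal is both. Fix an outcome with all these properties. All popular petals at $e$ are then congruent modulo $\Gamma=\sum_j\Gamma_j$.

Given $Q$, take $j$ from (iii). For each $e\in Q$, we can fix the other petals so that more than a $1-1/(4h)$ proportion of the choices at $e$ give a value in $\Gamma_j$. These choices are congruent to each other, so they are $j$-popular. Since $(h+1)/(4h)<1$, some flower on $Q$ has only popular petals and has its value in $\Gamma_j$. Thus every $r$-space $e$ has popular petals, and their common class $\sigma(e)$ satisfies $Q\equiv\sum_{e\in Q}\sigma(e)$ modulo $\Gamma$ for every $Q$. By linearity,
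\begin{equation}\label{eq:sigma}
J\equiv\sum_eJ(e)\sigma(e)\pmod\Gamma\qquad\text{for all }J\in\mc L.
\end{equation}

\emph{Conclusion.} Choose a popular petal at each $e\in R$ by Lemma~\ref{lem:greedy}. Here the families are $\{e\}$, the allowed $Y$ are the $(s-r)$-spaces for which $e+Y$ is the span of a popular petal, and $\omega=\Omega(\pi^{k-1})$. The chosen petals form an $O(N^{-\rho}\pi^{1-k})$-bounded list. Adding them to $\mc Q_0$ gives an $N^{-\xi}$-bounded list, which has the required property by \eqref{eq:sigma}.
\end{proof}

\subsection{Constructing the absorber}

\begin{proposition}\label{prop:abs}
Let $\eps>0$ be small in terms of $q$ and $\mc H$, and fix $0<\rho\le1/2$. Let $B_0,R\subseteq\Gr(V,r)$ be $\eps$-bounded and $N^{-\rho}$-bounded, respectively. There is an $o(1)$-bounded set $A$, disjoint from $B_0\cup R$, such that $A\cup J$ has a partition into copies of members of $\mc H$ for every $J\subseteq R$ with $J\in\mc L$.
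\end{proposition}
\begin{proof}
Take $\mc Q$ from Proposition~\ref{prop:gen}. For each triple $(Q,a,e)$, where $Q$ is an entry of $\mc Q$, $1\le a\le2\Delta$ and $e\in Q$, choose an $(r+s)$-space containing $e$. By Lemma~\ref{lem:greedy}, we can make these spaces $O(N^{-\xi})$-bounded, with their new $r$-spaces distinct and outside $B_0\cup R$. In each choose a copy $P\ni e$ of $H$, and call $P\setminus\{e\}$ the \emph{token} of $(Q,a,e)$.

For each $e$, order the entries of $\mc Q$ containing it. A \emph{group} is one of the following sets.
\begin{itemize}
\item The union over $e\in Q$ of the tokens of $(Q,a,e)$, for fixed $Q$ and $a$. This equals $\sum P-Q$.
\item A union of $\Delta$ tokens with the same $e$, coming from one entry or from two consecutive entries in the order for $e$. This equals $\sum P-\Delta e$.
\end{itemize}
For a group $T$, let $\mc F_T$ consist of the $(r+s)$-spaces of its tokens and, in the first case, the span of $Q$. By \eqref{eq:decode}, $T$ is an integer combination of copies, each lying in a member of $\mc F_T$. Apply Proposition~\ref{prop:finite} to $T$ in the span $U_T$ of $\mc F_T$. There are $O(1)$ configurations $(U_T,\mc F_T,T)$ up to isomorphism, so the added spaces $Y$ can all be given the same dimension $v=O(1)$.

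Each token is in $O(1)$ groups, so the families $\mc F_T$ form an $O(N^{-\xi})$-bounded list. Use Lemma~\ref{lem:greedy} to place the added spaces in $V$, with $Y\cap U_T=0$, avoiding $B_0$, $R$ and all tokens. We obtain disjoint sets $A_T$ such that both $A_T$ and $A_T\cup T$ have partitions into copies. Let $A$ be the union of the tokens and the sets $A_T$. It is $O(N^{-\xi})$-bounded.

Given $J\subseteq R$ in $\mc L$, choose $0\le c_Q<\Delta$ with $J+\sum c_QQ\equiv0\pmod\Delta$. Select the groups of the first kind with $a\le c_Q$. The number of tokens remaining at $e$ is
\[\sum_{Q\ni e}(2\Delta-c_Q)\equiv J(e)\pmod\Delta.\]
If $e\in J$, join one of them to $e$ to form a copy of $H$. The number left is divisible by $\Delta$, and each entry containing $e$ still supplies at least $\Delta$. List these tokens in the order for $e$ and cut the list into runs of length $\Delta$. Each run is a group, which we select. Finally, partition $A_T\cup T$ for each selected group, and $A_T$ for every other group.
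\end{proof}

\section{Approximate covering}\label{sec:approx}

Label each $s$-space independently by $0$ or $1$, with probabilities $\gamma_0=1/4$ and $\gamma_1=3/4$. Let $\mc C_i$ be the set of copies of $H$ whose span has label $i$. By Lemma~\ref{lem:conc}, whp the following holds for $i=0,1$.
\begin{enumerate}
\item[($\ast$)] Each $r$-space belongs to $(\gamma_i+o(1))D$ members of $\mc C_i$, and lies in $\Omega(N^s)$ $(r+s)$-spaces all of whose $s$-subspaces have label $i$.
\end{enumerate}
In this section we assume ($\ast$), take $\eps$ small, and fix a $2\eps$-bounded set $B$ of $r$-spaces. Constants in $O(\eps)$ terms do not depend on $\eps$.

\subsection{Regularizing}
The following is a weighted form of the regularity boost in \cite{GKLO,KSS}.

\begin{lemma}\label{lem:boost}
Let $i\in\{0,1\}$, and let $t\colon\Gr(V,r)\to[0,1+\eps]$ be at least $1-\eps$ outside $B$. There is $w\colon\mc C_i\to[0,3/2]$, vanishing on copies with two or more members in $B$, such that $\sum_{Q\ni e}w(Q)=\gamma_iDt(e)$ for every $e$.
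\end{lemma}
\begin{proof}
Give $Q\in\mc C_i$ the initial weight $1$ if $Q\cap B=\emptyset$, weight $t(e)$ if $Q\cap B=\{e\}$, and weight $0$ otherwise. By ($\ast$) and Lemma~\ref{lem:count}(c), the error at each $e$ is $O(\eps Dt(e))$. Also, $\Omega(N^s)$ of the $(r+s)$-spaces given by ($\ast$) contain no member of $B\setminus\{e\}$. Divide the error at $e$ equally among them, and cancel each share by a multiple of a fixed combination from \eqref{eq:decode}. This leaves the total weight at every other $r$-space unchanged.

A copy $Q$ lies in $O(N^r)$ spaces of dimension $r+s$. So its weight changes by $O(\eps)$ if $Q\cap B=\emptyset$. If $Q\cap B=\{e\}$, only the corrections for $e$ affect it, and the change is $O(\eps t(e))$. Other copies are not affected.
\end{proof}

\subsection{Rounding}
We use two known results. The theorem of Beck and Fiala \cite{BF} says that weights in $[0,1]$ on the edges of a $k$-uniform hypergraph can be rounded to $\{0,1\}$, keeping zero weights zero, so that each weighted degree changes by at most $k$. The second is due to Ehard, Glock, and Joos.

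\begin{theorem}[{\cite[Theorem~1.2]{EGJ}}]\label{thm:EGJ}
Fix $k\ge2$ and $0<\beta<1$, put $\eta=\beta/(50k^2)$, and let $d$ be large. Let $\mc G$ be a $k$-uniform hypergraph with degrees at most $d$, codegrees at most $d^{1-\beta}$, and at most $\exp(d^{\eta^2})$ edges. Take at most $\exp(d^{\eta^2})$ nonnegative weight functions $f$ on its edges, each with total weight $f(\mc G)\ge d^{1+\beta}\max f$. Then some matching $\mc M$ has $f(\mc M)=(1\pm d^{-\eta})f(\mc G)/d$ for all of them.
\end{theorem}

From now on $\beta=1/(2s)$ and $\eta=\beta/(50k^2)$.

\begin{proposition}\label{prop:approx}
Let $1\le\lambda\le D/2$, and let $G'\colon\Gr(V,r)\to\{0,\ldots,\lambda\}$ equal $\lambda$ outside $B$. There is a set $\mc B$ of copies of $H$, each with at most one member in $B$, such that $G'-\sum_{Q\in\mc B}Q$ is nonnegative and, as a list, $O(N^{-\eta})$-bounded. Moreover, each $r$-space belongs to $O(1)$ members of $\mc B\cap\mc C_0$.
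\end{proposition}
\begin{proof}
Put $\mu=\min(\lambda,\lceil k/\eps\rceil)$. If $\lambda=\mu$, let $\mc B_1=\emptyset$. Otherwise apply Lemma~\ref{lem:boost} with $i=1$ and $t=\max(G'-\mu,0)/(\lambda-\mu)$. Multiply the weights by $(\lambda-\mu)/(\gamma_1D)\le2/3$, and round them by the Beck--Fiala theorem to get $\mc B_1\subseteq\mc C_1$. In both cases $G''=G'-\sum_{Q\in\mc B_1}Q$ takes values in $[0,(1+\eps)\mu]$, and is at least $(1-\eps)\mu$ outside $B$.

Apply Lemma~\ref{lem:boost} with $i=0$ and $t=G''/\mu$, obtaining $w$. Form a hypergraph $\mc G$ on the vertices $(e,a)$ with $1\le a\le G''(e)$, as follows. Keep each $Q\in\mc C_0$ independently with probability $w(Q)/2$, and make it a hyperedge by choosing a uniformly random $a$ for each $e\in Q$. Every vertex has expected degree $D/(8\mu)$. By the Chernoff bound we may assume that all degrees are $(1\pm N^{-1/3})D/(8\mu)$. Let $d$ be the upper end of this range. The codegrees are $O(N^{s-r-1})\le d^{1-\beta}$.

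For an $(r-1)$-space $X$, let $V_X$ be the set of vertices $(e,a)$ with $X\leqslant e$, so that $|V_X|=\Theta(N)$. Weight each hyperedge by its number of vertices in $V_X$. The total weight is $(1-O(N^{-1/3}))d|V_X|\ge kd^{1+\beta}$. By Theorem~\ref{thm:EGJ}, some matching misses $O(N^{1-\eta})$ vertices of each $V_X$. Let $\mc B$ consist of its copies together with $\mc B_1$.
\end{proof}

\section{Final proofs}\label{sec:final}

\subsection{Undecorated patterns}

\begin{proof}[Proof of Theorem~\ref{thm:host}]
Let $B_0$ be the set on which $G\ne\lambda$, and put $\rho=\eta/(3k)$. Choose the labels of Section~\ref{sec:approx}. Independently, put each $r$-space outside $B_0$ into $R$ with probability $N^{-\rho}/2$. By the Chernoff bound and Lemmas~\ref{lem:count}(c) and~\ref{lem:conc}, we can fix an outcome in which ($\ast$) holds, $R$ is $N^{-\rho}$-bounded, and each $e$ belongs to $\Omega(N^{-(k-1)\rho}D)$ copies $Q\in\mc C_0$ with $Q\setminus\{e\}\subseteq R$. Call these copies the \emph{options} for $e$.

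Take $A$ from Proposition~\ref{prop:abs}. Apply Proposition~\ref{prop:approx} with $B=B_0\cup R\cup A$ and $G'=G-R-A$. We obtain $\mc B$ and an $O(N^{-\eta})$-bounded list of leftover $r$-spaces. Only $O(1)$ options for each $e$ are in $\mc B$; discard them.

Apply Lemma~\ref{lem:greedy} to the leftover list, with $\omega=\Omega(N^{-(k-1)\rho})$, avoiding the leftover $r$-spaces themselves. This is allowed since $2k\rho<\eta$. We get an option $Q$ for each leftover entry $e$, such that the sets $Q\setminus\{e\}$ are disjoint and contain no leftover $r$-space. In particular these options are distinct. Call their set $\mc B'$.

Now $G-\sum_{Q\in\mc B\cup\mc B'}Q=A\cup J$, where $J$ is the unused part of $R$. Both $G$ and $A$ lie in $\mc L$, so $J\in\mc L$. Hence $A\cup J$ has a partition into copies. None of these is in $\mc B$, because a member of $\mc B$ has an $r$-space outside $B$. None is in $\mc B'$, because a member of $\mc B'$ has an $r$-space in $R\setminus J$.
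\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are finitely many patterns in $\mb F_q^s$, and the case $|H|=1$ is trivial. Necessity follows by counting degrees. For $\lambda\le D/2$, sufficiency follows from Theorems~\ref{thm:lattice} and~\ref{thm:host} with $\mc H=\{H\}$. The set of all copies is a design of index $D$, so \eqref{eq:div} for $\lambda$ implies \eqref{eq:div} for $D-\lambda$. For $\lambda>D/2$ we therefore take the complement of a simple design of index $D-\lambda$ (the empty one if $\lambda=D$).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tile}]
If $p$ divides $|H|=g_0(H)$, then \eqref{eq:div} fails for $\lambda=1$ and $i=0$. Otherwise each $g_i(H)$ is prime to $p$, since the degrees of the $i$-spaces sum to $|H|\qb ri$. Then \eqref{eq:div} holds for $\lambda=1$ whenever $q^{n-r+1}\equiv1$ modulo $\prod_{i<r}g_i(H)\prod_{j=1}^r(q^j-1)$.
\end{proof}

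\subsection{Decorated patterns}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Necessity is clear, as a partition is locally resolvable with $c=1$.

Call an undecorated pattern $F$, in any dimension, \emph{solvable} if $\bigcup_{e\in F}\Omega_e$ has a partition into copies of the given decorated patterns. If solvable patterns exist, let $g_i^*$ be the greatest common divisor of $g_i(F)$ over all of them. A finite family attains these divisors, and we may include in it a pattern with at least two members. By Theorems~\ref{thm:lattice} and~\ref{thm:host}, $\Gr(V,r)$ is solvable whenever $n$ is large and
\begin{equation}\label{eq:star}
g_i^*\ \Big|\ \qb{n-i}{r-i}\qquad\text{for all }0\le i<r.
\end{equation}
So it is enough to show, for each $n\ge r$, that the hypothesis yields solvable patterns and implies \eqref{eq:star}. The solvable patterns used for this may depend on $n$.

Regard each nonempty intersection of a copy with $\Omega_e$ as a single edge, namely $e$ decorated by a subset of $\Omega_e$. Section~\ref{sec:exch} then applies. A \emph{tile} on $e$ is a set of such edges that partitions $\Omega_e$.

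\emph{Spreading a decomposition.} Let $\mc D$ be a locally resolvable $c$-fold decomposition of $\Omega(U)$, with its edges grouped into $c$ tiles on each $r$-space. Apply Lemma~\ref{lem:lift} with $|\mb K|>c$. Give the tiles labels in $\mb K$, distinct for tiles on the same $r$-space. Each edge of each member of $\mc D$ inherits the label of its tile. Lift every member by Lemma~\ref{lem:lift}(a). The resulting copies partition the union of the tiles $T^f$, where $T$ is a tile on $e$ and $\tau_e(f)$ is its label. These tiles lie on distinct $r$-spaces, which therefore form a solvable pattern $F$.

The members of $F$ inside $U$ are exactly the $r$-spaces with a tile labeled $0$. By Lemma~\ref{lem:lift}(c), each $i$-space has degree $0$ or $cp^{b_i}\qb{\dim U-i}{r-i}$ in $F$. In particular $p$ divides $|F|$. Taking $U=V$ and finitely many $c$ with greatest common divisor $1$, we see that $g_i^*$ divides $\qb{n-i}{r-i}$ times a power of $p$.

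\emph{Removing the power of $p$.} Since $g_i^*$ divides $|F|\qb ri$ for every solvable $F$, it remains to find a solvable pattern of size prime to $p$. Take $\mc D$ on $V$ with $p\nmid c$. Let its tiles be $T_1,\ldots,T_m$, where $m=c\qb nr$ is prime to $p$. For each $j$, spread $\mc D$ using a new summand, giving label $0$ to $T_j$ only. This partitions a set $T_j\cup Z_j$, where $Z_j$ is a union of tiles on $r$-spaces not contained in $V$, and the number of these tiles is $-1$ modulo $p$. Then
\[J=\bigcup_jZ_j=\sum_j(T_j\cup Z_j)-\sum_{Q\in\mc D}Q\]
is a union of tiles on distinct $r$-spaces, whose number is $-m$ modulo $p$. It is also an integer combination of copies of patterns occurring in $\mc D$. Proposition~\ref{prop:finite} gives a set $A$ in a larger space $U'$, a partition $\mc P$ of $A$, and a partition of $A\cup J$, both into such copies.

Let $\mc D'$ be the multiset union of the images of $\mc D$ under all injective linear maps $V\to U'$. It is a locally resolvable decomposition of $\Omega(U')$ and contains every member of $\mc P$. Fix one occurrence of each. Spread $\mc D'$, giving label $0$ exactly to the tiles that contain an edge of one of these occurrences. This is allowed because $A$ has at most one edge on each $r$-space. By Lemma~\ref{lem:lift}(b), we obtain a union $Z$ of tiles with a partition containing $\mc P$.

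The $r$-spaces of $Z$ inside $U'$ are those of $A$, so $Z$ and $J$ share no $r$-space. Replacing $\mc P$ by the partition of $A\cup J$ gives a partition of $Z\cup J$. The underlying $r$-spaces form a solvable pattern of size $-m$ modulo $p$, as required.
\end{proof}

\end{document}
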